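\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{mainclly}[mainthm]{Corollary}
\newtheorem*{conj*}{Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SR}{\mathcal R}
\newcommand{\SG}{\mathcal G}
\newcommand{\SU}{\mathcal U}
\newcommand{\SL}{\mathcal L}
\newcommand{\SA}{\mathcal A}
\newcommand{\II}{\mathsf I}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Diff}{Diff}
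\numberwithin{equation}{section}

\title{Entropy Flexibility of Generic Dynamical Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Arbieto, Oprocha and Rego conjectured that entropy flexibility is $C^1$-generic among diffeomorphisms and among vector fields, and proved this for surface diffeomorphisms and three-dimensional flows. We prove their conjecture on closed manifolds of every dimension. The main step is that every ergodic measure of positive entropy is approximated by horseshoes of $C^1$-close systems. No hyperbolicity or domination is assumed, and singularities are allowed. It also follows that generic systems are continuity points of the topological entropy, and that Katok's intermediate entropy conjecture and Shub's entropy conjecture hold $C^1$-generically.
\end{abstract}

\maketitle

\section{Introduction}

The topological entropy $h_{top}(f)$ records the complexity of a dynamical system in one number. By the variational principle, it is the supremum of the entropies $h_\mu(f)$ of the ergodic measures. The principle does not say which smaller values occur, either for measures or for subsystems. This leads to the next two notions. The first goes back to Katok \cite{Ka}, and the second is due to Arbieto, Oprocha and Rego \cite{AOR}.

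\begin{definition}
A map or flow $f$ has the \emph{intermediate entropy property} if each $c\in[0,h_{top}(f))$ is the entropy of an ergodic measure. It has \emph{entropy flexibility} if each such $c$ is, in addition, the topological entropy of a compact invariant set.
\end{definition}

Katok obtained the first property for $C^{1+\alpha}$ surface diffeomorphisms and conjectured it for $C^2$ diffeomorphisms in all dimensions. Lin and Tian \cite{LT} recently found $C^\infty$ counterexamples on every closed manifold of dimension at least three. So these properties can only be expected for typical systems.

\begin{conj*}[{\cite[Conjecture 1]{AOR}]}
A $C^1$-generic diffeomorphism in dimension at least two, and a $C^1$-generic vector field in dimension at least three, have entropy flexibility.
\end{conj*}

In \cite{AOR}, entropy flexibility is proved for suspensions of shifts of finite type, and the conjecture is deduced for diffeomorphisms of surfaces and vector fields on $3$-manifolds. In higher dimension that paper treats star flows and other classes with a weak form of hyperbolicity. Hou, Lin, Tian, Yuan and Zhao \cite{HLTYZ} have since given refinements for expansive systems with shadowing and for several classes of shifts.

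To go further, one needs horseshoes carrying almost all of the entropy. In the $C^1$ setting they are known to approximate a hyperbolic measure whose stable and unstable bundles form a dominated splitting (Gelfert \cite{Ge}). For generic diffeomorphisms, they also approximate a measure whose support has no dominated splitting at all (Buzzi, Crovisier and Fisher \cite[Theorem 6]{BCF}). On surfaces these two cases suffice; see also \cite{WL}. In higher dimension, a measure of positive entropy may have zero exponents, or a dominated splitting of the wrong index. Such measures have been treated under extra assumptions, such as a one-dimensional center and minimal strong foliations \cite{YZ}. Our first result needs no assumption of this kind. In all that follows, $M$ is a closed Riemannian manifold.

\begin{definition}
A sequence of horseshoes $\Lambda_n$, possibly of different systems, \emph{approximates} a measure $\mu$ of entropy $h$ if:
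\begin{enumerate}
\item $\liminf h_{top}(\Lambda_n)\ge h$;
\item $\Lambda_n\to\supp\mu$ in the Hausdorff metric;
\item $\nu_n\to\mu$ for every choice of invariant probabilities $\nu_n$ on $\Lambda_n$.
\end{enumerate}
\end{definition}

\begin{mainthm}\label{A}
Let $\mu$ be an ergodic measure of positive entropy for a $C^1$ vector field $X$ on $M$. Then there are vector fields $X_n\to X$ in the $C^1$ topology and horseshoes $\Lambda_n$ of $X_n$ which approximate $\mu$. The same holds for $C^1$ diffeomorphisms.
\end{mainthm}

Our second result contains both parts of the conjecture.

\begin{mainthm}\label{B}
A $C^1$-generic vector field on $M$, and a $C^1$-generic diffeomorphism of $M$, have the following properties.
\begin{enumerate}
\item Every ergodic measure of positive entropy is approximated by horseshoes of the system itself.
\item Every $c\in[0,h_{top})$ is the entropy of a strictly ergodic subsystem. In particular, the system has entropy flexibility.
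\item The system is a continuity point of $h_{top}$ in the $C^1$ topology.
\end{enumerate}
\end{mainthm}

Shub's entropy conjecture asserts that $h_{top}(f)$ is at least the logarithm of the spectral radius of $f_*$ on $H_*(M;\R)$. It is known for $C^\infty$ maps \cite{Yo} and for $C^1$ diffeomorphisms away from tangencies \cite{LVY}.

\begin{mainclly}\label{C}
A $C^1$-generic diffeomorphism of $M$ has the intermediate entropy property and satisfies Shub's entropy conjecture.
\end{mainclly}

\begin{remark}
The examples of \cite{LT} have exactly two ergodic entropies and are limits of diffeomorphisms with zero entropy. Hence, for diffeomorphisms, no item of Theorem \ref{B} holds without genericity.
\end{remark}

We now describe the proof of Theorem \ref{A}. If $\mu$ has entropy $h>0$, a typical orbit segment of length $T$ does not approach itself more closely than $e^{-o(T)}$. One perturbation can then almost close about $e^{hT}$ such segments. We add a \emph{random} smooth perturbation at a smaller, but still subexponential, scale. Along each segment it acts independently at different times, which allows us to show that some realization has about $e^{hT}$ hyperbolic periodic orbits. Its $C^2$ norm is only $e^{o(T)}$, and this is enough to assemble many of them into a horseshoe.

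Several ingredients are borrowed. The closing step uses Mai's lemma \cite{Mai} and the density argument of Ma\~n\'e's ergodic closing lemma \cite{Ma}. The recurrence estimate is in the spirit of \cite{OW}. Expansion is preserved by a variant of Millionshchikov's rotation method \cite{Mi}, and periodic orbits are counted as in the Kac--Rice formula. The last step is a quantitative form of Katok's horseshoe construction \cite{Ka,KH}.

Section \ref{s2} fixes notation and recalls the results we use. Section \ref{s3} proves Theorem \ref{A} for vector fields, and Section \ref{s4} derives Theorem \ref{B} for them. Section \ref{s5} transfers both results to diffeomorphisms and proves Corollary \ref{C}.

\section{Preliminaries}\label{s2}

\subsection{Flows and horseshoes}
The flow of a vector field $Y$ is denoted by $\phi^Y$. At a regular point $x$, the \emph{linear Poincar\'e flow} $\psi^Y_t(x)\colon Y(x)^\perp\to Y(\phi_t^Yx)^\perp$ is $D\phi^Y_t(x)$ followed by orthogonal projection. It is the derivative of the holonomy between sections orthogonal to $Y$. For the field $X$ we omit the superscript.

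A \emph{horseshoe} of a diffeomorphism is a locally maximal hyperbolic set conjugate to a transitive shift of finite type with positive entropy. For a flow we require conjugacy to a suspension of such a shift under a continuous roof. Horseshoes persist under $C^1$ perturbation, and the set, its invariant measures and its entropy vary continuously \cite[Chapter 18]{KH}. A compact invariant set without singularities is hyperbolic if its linear Poincar\'e flow is hyperbolic \cite{Do}. A system is \emph{strictly ergodic} if it is minimal and uniquely ergodic.

\subsection{Local entropy}
Let $B_T(x,\delta)$ be the set of $x'$ with $d(\phi_tx,\phi_tx')\le\delta$ for $0\le t\le T$. If $\mu$ is ergodic for $\phi_1$ and has entropy $h$, the Brin--Katok theorem \cite{BK} gives, for almost every $x$,
\begin{equation}\label{BK}
\lim_{\delta\to0}\liminf_{T\to\infty}\frac{-\log\mu(B_T(x,\delta))}{T}
=\lim_{\delta\to0}\limsup_{T\to\infty}\frac{-\log\mu(B_T(x,\delta))}{T}=h .
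\end{equation}

\subsection{Mai's lemma}
The next statement is the linear algebra behind the $C^1$ closing lemma \cite{Mai}; see also \cite{We,Ri}. We write $B(\rho)$ for the open ball of radius $\rho$ about $0\in\R^m$.

\begin{lemma}[Mai]\label{mai}
Let $|\cdot|_1,|\cdot|_2,\dots$ be Euclidean norms on $\R^m$ and let $\theta>0$. There are $\ell_0\ge1$ and $K>1$ with the following property. If $w_0,\dots,w_q$ are distinct points, $q\ge1$, and $w_0,w_q\in B(\rho)$, then there are $a<b$ and points $c_0=w_b,c_1,\dots,c_{\ell_0}=w_a$ in $B(K\rho)$ such that
$$|c_i-c_{i-1}|_i\le\theta\dist_i(c_{i-1},A)\qquad(1\le i\le\ell_0),$$
where $A=\{w_j:a<j<b\}\cup(\R^m\setminus B(K\rho))$.
\end{lemma}

\subsection{Hyperbolic sequences}\label{hypseq}
Let $(A_j)_{j\in\Z}$ be matrices with $\sup\|A_j^{\pm1}\|<\infty$, and put $A_{a,b}=A_{b-1}\cdots A_a$. The sequence is \emph{$(\Theta,\kappa)$-hyperbolic} if there are projections $\pi_j$ with $\pi_{j+1}A_j=A_j\pi_j$ and
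$$\|A_{a,b}(I-\pi_a)\|\le\Theta e^{-\kappa(b-a)},\qquad\|A_{a,b}^{-1}\pi_b\|\le\Theta e^{-\kappa(b-a)}\qquad(a\le b).$$
In that case the operator $(\SL u)_j=u_{j+1}-A_ju_j$ is invertible on $\ell^\infty$, and $\|\SL^{-1}\|\le2\Theta/(1-e^{-\kappa})$. Conversely, if $\SL$ is invertible, the sequence is hyperbolic, with constants depending only on bounds for $\|\SL^{-1}\|$ and $\|A_j^{\pm1}\|$ \cite[\S7.6]{He}.

\subsection{Poisson processes}
Let $\omega$ be a Poisson process with finite non-atomic intensity $\II$. Let $\SA$ be a measurable set of $q$-tuples, and let $F(\xi)$ be a set depending measurably on $\xi\in\SA$. Call $\xi$ \emph{realized} if its entries are distinct points of $\omega$ and no other point of $\omega$ lies in $F(\xi)$. The multivariate Mecke formula \cite[Chapter 4]{LP} gives
\begin{equation}\label{mecke}
\mathbb E\,\#\{\xi\in\SA:\xi\text{ is realized}\}=\int_{\SA}e^{-\II(F(\xi))}\,d\II^q(\xi).
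\end{equation}

\section{Horseshoes and Perturbations of Vector Fields}\label{s3}

In this section $\dim M=m+1$, and $\mu$ is an ergodic measure of $X$ with entropy $h>0$. Thus almost every point is regular and non-periodic. The symbol $C_0$ denotes constants depending only on $M$. We fix smooth functions $\alpha,\beta\colon\R\to[0,1]$ with $\alpha=0$ and $\beta=1$ on $(-\infty,\frac14]$, $\alpha=1$ on $[\frac34,\infty)$, and $\beta=0$ on $[\frac12,\infty)$.

Theorem \ref{A} is unaffected if $X$ is multiplied by a positive constant. Taking a small constant outside a countable set \cite{PS}, we may assume the following.
\begin{itemize}
\item The measure $\mu$ is ergodic for $\phi_N$, for every integer $N\ge1$.
\item For all $Y$ near $X$, we have $|Y|\le1$ and $\phi_t^Y$ is $e^{|t|/4}$-Lipschitz. For $|t|\le10$, in normal coordinates at any point, $D\phi^Y_t$ and the metric are within $1/100$ of the identity along the orbits starting near the origin.
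\end{itemize}
Since $Y(\phi^Y_tx)=D\phi_t^YY(x)$, regular arcs of duration at most $10$ are nearly straight and have nearly constant speed, even close to a singularity. We call them \emph{short arcs}. A short arc crosses at most once a small geodesic disc which is almost orthogonal to the field.

\subsection{Preliminary Results}
Let $\lambda_1\ge\dots\ge\lambda_m$ be the Lyapunov exponents of $\psi$ for $\mu$, and let $k$ be the number of positive ones. Ruelle's inequality for $X$ and $-X$ gives $1\le k<m$. Put $\chi_0=0$, $\chi_i=\lambda_1+\dots+\lambda_i$ and $\chi=\chi_k=\max_i\chi_i$. If $0<2\kappa\le\lambda_k$, then
\begin{equation}\label{gap}
\chi_i-i\kappa\le(\chi-k\kappa)-\kappa\qquad\text{for all }i\ne k.
\end{equation}
Define
$$\Delta_N(x)=\sum_{i=1}^m\bigl|\log\|{\wedge^i}\psi_N(x)\|-N\chi_i\bigr|.$$
By Kingman's theorem, $\frac1N\int\Delta_Nd\mu\to0$. For $|t|\le1$, the difference $\Delta_N\circ\phi_t-\Delta_N$ is bounded independently of $N$. So Birkhoff's theorem for $\phi_N$ provides numbers $\tau_N\to0$ such that, at every point $x$ of almost every orbit,
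\begin{equation}\label{tau}
\limsup_{T\to\infty}\frac1T\sum_{0\le j\le T/N}\Delta_N(\phi_{jN}x)<\tau_N\qquad\text{for all }N\ge1.
\end{equation}

The first lemma says that typical orbits approach themselves slowly.

\begin{lemma}\label{sep}
For almost every $x$,
$$\sigma_T(x):=\min\{d(\phi_tx,\phi_{t'}x):t,t'\in[0,T],\ |t-t'|\ge1\}=e^{-o(T)}.$$
\end{lemma}

\begin{proof}
We first treat $\sigma'_T(x)=\min_{1\le t\le T}d(x,\phi_tx)$. Fix $a\in(0,1)$, and $\eps>0$ with $(1+a)(h-\eps)>h+\eps$. Given $\delta$ and $T_0$, let $\SG$ be the set of $x$ such that
$$\mu(B_T(x,\delta/2))\ge e^{-T(h+\eps)},\qquad\mu(B_T(x,3\delta))\le e^{-T(h-\eps)}\qquad(T\ge T_0).$$
By \eqref{BK}, countably many such sets cover almost all of $M$. Let $E_n$ be the set of $x\in\SG$ with $d(x,\phi_tx)<e^{-an}$ for some $t\in[n,n+1]$. Split it into $\lceil1/\delta\rceil$ pieces on which $t$ varies by at most $\delta$.

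Suppose that $x,x'$ lie in one piece, with times $t,t'$, and that $x'\in B_{n+1}(x,\delta)$. For large $n$ and $n+1\le v\le(1+a)n$,
$$d(\phi_vx,\phi_vx')\le2e^{-an/2}+d(\phi_{v-t}x,\phi_{v-t'}x')\le3\delta .$$
Hence $x'\in B_{(1+a)n}(x,3\delta)$. A maximal $(n+1,\delta)$-separated subset of a piece has at most $e^{(n+1)(h+\eps)}$ points. Therefore
$$\mu(E_n)\le\lceil1/\delta\rceil\, e^{(n+1)(h+\eps)-(1+a)n(h-\eps)},$$
which is summable. As $a$ is arbitrary, the Borel--Cantelli lemma gives $\sigma'_T=e^{-o(T)}$ almost everywhere.

By Egorov's theorem this estimate is uniform on a set $F$ of positive measure. By Birkhoff's theorem, for almost every $x$ and every $t\in[0,T]$ there is $u\ge0$ with $\phi_{t+u}x\in F$, where $u=o(T)$ uniformly in $t$. For $t+1\le t'\le T$ we get $d(\phi_tx,\phi_{t'}x)\ge e^{-u}\sigma'_T(\phi_{t+u}x)=e^{-o(T)}$.
\end{proof}

The second lemma is the standard elementary perturbation.

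\begin{lemma}\label{push}
Let $z$ be regular and $0<\theta<1/100$. Suppose that $\rho$ is small enough, $a$ is close enough to $z$, and $d(a,b)\le\theta\rho$. Then there is a field $V$ with $\|V\|_{C^1}\le C_0\theta$ and $|V|\le C_0\rho$, supported within distance $\rho$ of $\phi_{[1/4,3/4]}(a)$, such that $\phi_1^{X+V}(a)=\phi_1(b)$ and $d(\phi_t^{X+V}a,\phi_ta)\le\rho$ for $0\le t\le1$.
\end{lemma}

\begin{proof}
In normal coordinates at $z$ put $\xi(t)=\phi_tb-\phi_ta$, $\gamma(t)=\phi_ta+\alpha(t)\xi(t)$ and
$$e=\dot\gamma-X(\gamma)=X(\phi_ta)-X(\gamma)+\tfrac{d}{dt}(\alpha\xi).$$
The function $e$ is $C^1$, vanishes outside $[\frac14,\frac34]$, and satisfies $|e|\le C_0\theta\rho$. By uniform continuity of $DX$, we have $\dot e\to0$ uniformly as $\rho\to0$. The curve $\gamma$ is a graph of bounded slope over the axis $\R X(z)$. Let $t(p)$ be the time at which $\gamma$ has the same projection to this axis as $p$, and set
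$$V(p)=\beta\bigl(|p-\gamma(t(p))|/\rho\bigr)\,e(t(p)).$$
Then $\gamma$ is an orbit of $X+V$, and $\|DV\|\le C_0\sup|e|/\rho+C_0\sup|\dot e|/|X(z)|$.
\end{proof}

The third lemma prevents cancellations in products of matrices.

\begin{lemma}\label{rot}
For $0<\eta<1$ there are $c>0$ and a finite set $\SR\ni I$ of matrices with $\|R-I\|\le\eta$ such that, for all $A,A'\in GL(m,\R)$,
$$\max_{R\in\SR}\|{\wedge^k}(A'RA)\|\ge c\|{\wedge^k}A'\|\|{\wedge^k}A\|,\qquad
\max_{R\in\SR}|\tr{\wedge^k}(RA)|\ge c\|{\wedge^k}A\|.$$
\end{lemma}

\begin{proof}
The $k\times k$ minors are linearly independent polynomials. So the operators $\wedge^kR$ with $\|R-I\|\le\eta$ span $\operatorname{End}(\wedge^k\R^m)$. Choose a finite set $\SR\ni I$ for which they still span. If $\mathsf A,\mathsf A'$ are non-zero endomorphisms of $\wedge^k\R^m$, then neither $\mathsf A'(\wedge^kR)\mathsf A$ nor $\tr((\wedge^kR)\mathsf A)$ vanishes for all $R\in\SR$. Homogeneity and compactness give $c$.
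\end{proof}

\subsection{Proof of Theorem \ref{A} for Vector Fields}
We divide the proof into three propositions. Each concerns objects indexed by a sequence of times $T\to\infty$. The symbols $o(\cdot)$ and $O(\cdot)$ refer to this sequence and are uniform in the points involved. Curves \emph{converge to $\mu$} if their time averages tend to $\mu$ and their images tend to $\supp\mu$.

\begin{proposition}\label{P1}
Let $\eps,\eta>0$. There are $\ell,\delta>0$ and a sequence $T\to\infty$ with the following property. For each $T$ there are a number $s=e^{-o(T)}\le T^{-2}$, a field $V$ with $\|V\|_{C^1}\le\eta$, a point $y$, and a finite set $E$ with $\#E\ge e^{(h-\eps)T}$, such that the orbits $\gamma_x(t)=\phi_t^{X+V}(x)$, for $x\in E$ and $0\le t\le T$, satisfy:
\begin{enumerate}[(a)]
\item $\gamma_x(0)$ and $\gamma_x(T)$ are within $s^4$ of $y$;
\item $|\dot\gamma_x|\ge s$, and $d(\gamma_x(t),\gamma_x(t'))\ge s$ whenever $1\le|t-t'|\le T-1$;
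\item $\gamma_x([0,T-\ell])$ is at distance at least $s$ from $\supp V$;
\item $\max_td(\gamma_x(t),\gamma_{x'}(t))>\delta$ if $x\ne x'$;
\item the curves $\gamma_x$ converge to $\mu$, and for each $N$ and all large $T$,
$$\sum_{0\le j\le T/N}\Delta_N(\phi_{jN}x)\le\tau_NT\qquad(x\in E).$$
\end{enumerate}
\end{proposition}

\begin{proposition}\label{P2}
Let $0<\eps<h/2$ and let $\SU$ be a $C^1$ neighborhood of $X$. There are $\kappa\in(0,\lambda_k/2]$ and a sequence $T\to\infty$ with the following property. For each $T$ there are
\begin{itemize}
\item a smooth field $Y\in\SU$ with $\|Y\|_{C^2}\le e^{o(T)}$,
\item a geodesic $m$-disc $S$, whose radius is $e^{-o(T)}$ and tends to zero, and whose angle with $Y$ is $\pi/2+o(1)$,
\item a finite set $P$ in the concentric disc of half the radius, with $\#P\ge e^{(h-2\eps)T}$,
\end{itemize}
such that each $p\in P$ is periodic for $Y$ with period $T_p=T+o(1)$, and:
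\begin{enumerate}[(i)]
\item $|Y|\ge e^{-o(T)}$ on its orbit, and $d(\phi^Y_tp,S)\ge e^{-o(T)}$ for $1\le t\le T-1$;
\item $\|{\wedge^i}\psi^Y_t\|\le e^{t(\chi_i-i\kappa)+o(T)}$ at all points of its orbit, for all $i$ and $0\le t\le T_p$;
\item $|\tr{\wedge^k}\psi^Y_{T_p}(p)|\ge e^{T(\chi-k\kappa)-o(T)}$;
\item these periodic orbits converge to $\mu$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{P3}
In the setting of Proposition \ref{P2}, for large $T$ the field $Y$ has a horseshoe of entropy at least $h-2\eps-o(1)$. Each of its orbits is a concatenation of arcs of duration $T+o(1)$, each uniformly $o(1)$-close to $t\mapsto\phi_t^Y(p)$ for some $p\in P$.
\end{proposition}

We first deduce the theorem from these statements.

\begin{proof}[Proof of Theorem \ref{A} for vector fields]
Fix $\eps$ and $\SU$. By (iv) and Proposition \ref{P3}, the horseshoes tend to $\supp\mu$ as $T\to\infty$. Each of their ergodic measures is a limit of convex combinations of time averages over the arcs above. So all their invariant measures lie in any given closed convex neighborhood of $\mu$ once $T$ is large. Now let $\eps\to0$, shrink $\SU$ to $X$, and take a diagonal sequence.
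\end{proof}

\subsection{Proof of Proposition \ref{P1}}
Take a small transverse disc $S$ through a regular point of $\supp\mu$, and identify it with an open subset of $\R^m$. In a flow box around $S$ we have $\mu=\nu\times dt$, and almost every orbit visits a given measurable set $A\subset S$ with frequency $\nu(A)$.

Equidistribution, \eqref{BK}, \eqref{tau} and Lemma \ref{sep} hold at all points of almost every orbit, hence along the orbit of $\nu$-almost every point. Egorov's theorem gives $\delta\in(0,1)$ and a set $\SG\subset S\cap\supp\mu$ with $\nu(\SG)>0$ and two properties. First, for each integer $a\ge0$, equidistribution, Lemma \ref{sep} and each inequality in \eqref{tau} hold uniformly on $\phi_a(\SG)$. Second,
\begin{equation}\label{ball}
\mu(B_n(w,2\delta))\le e^{-n(h-\eps/2)}\qquad\text{for all large $n$ and all }w\in\SG.
\end{equation}
By the Besicovitch differentiation theorem, we can choose a $\nu$-density point $z\in\SG$ of $\SG$ such that, with $z$ as origin, $\nu(B(\rho))\ge\rho^{m+1}$ for all small $\rho$. The point $z$ is not periodic.

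Let $P_i$ be the holonomy from a neighborhood of $z$ in $S$ to the normal disc at $\phi_i(z)$, and put $|v|_i=|DP_i(z)v|$. Fix $\theta>0$, small in terms of $\eta$ and $M$, and take $\ell_0,K$ from Lemma \ref{mai}. In this subsection the constants $c,C$ may depend on all these choices.

Call $w\in B(K\rho)$ \emph{$\rho$-closable} if there are a time $t(w)>0$ and points $c_0,\dots,c_{\ell_0}\in B(K\rho)$ with $c_0=w':=\phi_{t(w)}(w)$, $c_{\ell_0}=w$ and
$$|c_i-c_{i-1}|_i\le\theta\rho_i,\qquad\rho_i:=\dist_i(c_{i-1},A_w).$$
Here $A_w$ is the union of $\R^m\setminus B(K\rho)$ and $S\cap\phi_{(0,t(w))}(w)$. Sets defined by the existence of such data are analytic, hence measurable.

\begin{claim}
There are sequences $\rho\to0$ and $n\to\infty$ such that the $\rho$-closable points $w\in\SG$ with $t(w)\in[n,n+1)$ have $\nu$-measure $e^{-o(n)}$.
\end{claim}

\begin{proof}
Apply Lemma \ref{mai} to the visits of a typical orbit to $B(K\rho)$, from one visit to $B(\rho)$ up to the next. One of them, other than the last, is $\rho$-closable. Comparing frequencies, we see that the $\rho$-closable points have measure at least $\nu(B(\rho))$.

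There are arbitrarily small $\rho$ with $\nu(B(K\rho))\le K^{m+2}\nu(B(\rho))$, since otherwise $\nu(B(\rho))=O(\rho^{m+2})$. Along these radii, density gives $\nu(B(K\rho)\setminus\SG)=o(\nu(B(\rho)))$. Thus the $\rho$-closable points of $\SG$ have measure at least $\rho^{m+1}/2$. For some $n$, those with $t(w)\in[n,n+1)$ have measure at least $\rho^{m+1}/(4n^2)$. Since $z$ is not periodic, $n\to\infty$ as $\rho\to0$. Finally, $C\rho\ge d(w,w')\ge\sigma_{n+1}(w)=e^{-o(n)}$.
\end{proof}

Let $\sigma=e^{-o(n)}\le n^{-2}$ be a lower bound for $\sigma_{2n}$ on $\SG$, and put $s=\sigma^2$. For a point as in the claim, $\dist_i(c_i,A_w)$ lies between $(1-\theta)\rho_i$ and $(1+\theta)\rho_i$. Only finitely many norms are involved, so the numbers $\rho_i$ are mutually comparable. Since $\sigma\le d(w,w')\le C\max_i\rho_i$, all of them are at least $c\sigma$.

The data $(t(w),c_i,\rho_i)$ range over a set of bounded diameter and fixed dimension. Hence there is a set $F$ of such points, with $\nu(F)=e^{-o(n)}$, on which the data vary by less than $s^5$. Fix $w_*\in F$, let $c_i,\rho_i$ now be its data, and set
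$$U=\bigcup_{i=1}^{\ell_0}\{u:|u-c_{i-1}|_i\le\rho_i/2\}.$$
Then
\begin{equation}\label{avoid}
\dist(U,A_w)\ge c\sigma\qquad\text{for every }w\in F.
\end{equation}

For small $\rho$, the map $(u,t)\mapsto\phi_t(u)$ gives coordinates on a flow box $\Pi=B(K\rho)\times(-2,\ell_0+4)$, with bi-Lipschitz constant independent of $\rho$. For $1\le i\le\ell_0$, apply Lemma \ref{push} at $\phi_i(z)$ with $a=P_i(c_{i-1})$, $b=P_i(c_i)$, radius $\rho_i/10$, and $20\theta$ in place of $\theta$. The resulting field $V_i$ is supported in $U\times(i,i+1)$. These supports are disjoint, so $V=\sum V_i$ satisfies $\|V\|_{C^1}\le C_0\theta\le\eta$.

The $(X+V)$-orbit of $w_*'$ runs over $U$ until it reaches $y:=(w_*,\ell_0+2)$. Along the way its second coordinate equals the elapsed time up to $o(1)$. For $w\in F$, put $x=\phi_{\ell_0+2}(w)$. The $X$-orbit from $x$ to $w'$ meets $\Pi$ only in
$$\{w\}\times[\ell_0+2,\ell_0+4),\qquad\text{lines over points of }A_w,\qquad\{w'\}\times(-2,0].$$
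By \eqref{avoid}, it stays at distance at least $c\sigma$ from $\supp V$. In particular, $y$ is periodic for $X+V$, with a period $T=t(w_*)+o(1)$. From its passage through $w'$ until time $T$, the curve $\gamma_x$ is within $O(s^5)$ of $\gamma_y$, by Gronwall's inequality. This proves (a) and (c), with $\ell=\ell_0+3$.

We check (b). Before the passage through $w'$, both the separation and the bound on the speed follow from $\sigma_{2n}(w)\ge\sigma$. After it, the speed is bounded below by a constant, and $\gamma_x(t)$ is within $O(s^5)$ of $U\times[0,\ell_0+2]$. Such a point is at distance at least $c\sigma$ from $M\setminus\Pi$ and from the lines over $A_w$. The remaining points of $\gamma_x$ belong to its first and last passages through $\Pi$. There the second coordinate equals the time modulo $T$, up to a constant and an error $o(1)$. This gives (b). Item (e) follows from the choice of $\SG$, because $\Pi$ is $o(1)$-close to the orbit of $z\in\supp\mu$.

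Finally, let $F'$ be a maximal $(n,\delta)$-separated subset of $F$, and let $E=\phi_{\ell_0+2}(F')$. The sets $B_n(w,2\delta)$, $w\in F'$, cover $\phi_{[0,\delta]}(F)$, which has measure $\delta\nu(F)$. By \eqref{ball}, $\#E\ge e^{(h-\eps)T}$ for large $T$. Two points of $F'$ can only separate after time $\ell_0+2$, so (d) holds. \qed

\subsection{Proof of Proposition \ref{P2}}
Fix $\eta>0$, small in terms of $\SU$ and $M$. Take $\SR$ from Lemma \ref{rot}, and take the objects of Proposition \ref{P1}. Let $L\ge10$ be a large integer, independent of $T$, to be chosen below. Put
$$\kappa=\eta/L,\qquad r=s^3.$$
The constants $c,C$ may now depend on $\eta$, but not on $L$ or $T$. The terms $O(\cdot)$ and $o(\cdot)$ may depend on $L$ and $\ell$.

\subsubsection*{Step 1: smoothing and local perturbations}
Using a fixed partition of unity, convolve $X$ and $V$ in charts with an even kernel of width $r$. This gives smooth fields $X',V'$ with $C^j$ norms $O(r^{1-j})$ for $j\ge1$. Since $DX$ is uniformly continuous,
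\begin{equation}\label{moll}
\|X'-X\|_{C^0}=o(r),\qquad\|X'-X\|_{C^1}=o(1),\qquad\|X'\|_{C^2}=o(1/r).
\end{equation}
The field $V$ depends on $T$. For it we only use that $\|V'\|_{C^1}\le C_0\eta$, that $\|V'-V\|_{C^0}=O(r)$, and that $\supp V'$ lies within $O(r)$ of $\supp V$. We write $\phi'$ for the flow of $X'$.

For regular $z$, identify $X(z)^\perp$ with $\R^m$ by an isometry depending measurably on $z$. Let $S_z$ be the section parametrized by $u\mapsto\exp_z(ru)$. We always use the magnified coordinate $u$ on it. Put
$$S_z(K)=\{|u|\le K\},\qquad Q_z(K)=\phi'_{[0,1]}(S_z(K)).$$

\begin{claim}\label{hol}
Suppose that $|X(z)|\ge s/4$, $t=O(1)$ and $d(\phi_tz,z')=O(r)$. On bounded subsets of $S_z$, the $X'$-holonomy to $S_{z'}$ is defined with transit time $t+O(r/s)$. It is $o(1)$-close in $C^1$ to an affine map whose linear part is $\psi_t(z)$ followed by an isometry. If $z'=\phi_tz$, this affine map is $\psi_t(z)$.
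\end{claim}

\begin{proof}
Magnify normal coordinates at $z$ and $z'$ by $1/r$. By \eqref{moll}, on bounded sets $\phi'_t$ becomes $o(1)$-close in $C^1$ to an affine map with linear part $D\phi_t(z)$, followed by parallel transport. This map is linear if $z'=\phi_tz$. Since $1/|X(z')|=O(1/s)$, the direction of $X'$ near $z'$ is $O(r/s)$-close, in the magnified $C^1$ norm, to the constant direction of $X(z')$. So projection to $S_{z'}$ along $X'$ takes time $O(r/s)$ and is $o(1)$-close in $C^1$ to orthogonal projection.
\end{proof}

\begin{claim}\label{kick}
Fix $K_0\ge1$ and put $K=K_0/\eta$. Let $|X(z)|\ge s/4$, $\|B-I\|\le2\eta$ and $|b|\le K_0$. For large $T$ there is a smooth field $W=W_{z,B,b}$, supported in the interior of $Q_z(K)$, such that
$$\|W\|_{C^0}=O(r),\qquad\|W\|_{C^1}\le C_0\eta,\qquad\|W\|_{C^2}\le e^{o(T)},$$
and $\phi_1^{X'+W}(u)=\phi'_1(Bu+b)$ for all $u\in S_z(K_0)$.
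\end{claim}

\begin{proof}
The maps $u\mapsto u+\alpha(t)\beta(|u|/K)((B-I)u+b)$ form an isotopy of $\R^m$. Its generator $w(u,t)$ satisfies $|\partial_uw|\le C_0\eta$ and $|w|+|\partial_tw|=O(1)$. Let $\Phi(u,t)=\phi'_t(\exp_z(ru))$, and define $W$ by $W\circ\Phi=\partial_u\Phi\cdot w$. In the coordinates $(u,t)$ the field $X'+W$ is $(w,1)$, which gives the last assertion.

By \eqref{moll}, we have $|\partial_u\Phi|+|\partial_t\partial_u\Phi|\le C_0r$ and $|\partial_u^2\Phi|=o(r)$. The $u$- and $t$-components of $D\Phi^{-1}$ are bounded by $C_0/r$ and $C_0/s$. Hence
$$\|DW\|\le\bigl(o(r)+C_0\eta r\bigr)\frac{C_0}r+O(r)\frac{C_0}s,$$
which gives the $C^1$ bound. The $C^2$ norm is bounded by a fixed power of $1/r$.
\end{proof}

\subsubsection*{Step 2: the random field}
Write $Q_z=Q_z(12/\eta)$, and set
$$\Gamma=\phi^{X+V}_{[-\ell,1]}(y),\qquad Z=\{z:|X(z)|\ge s/4,\ d(Q_z,\Gamma)\ge s/2\}.$$
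Let $\omega$ be the Poisson process of triples $(z,B,b)\in Z\times e^{-\eta}\SR\times\{|b|\le12\}$ whose intensity $\II$ is the product of
$$\frac{d\operatorname{vol}(z)}{L\,r^m|X(z)|}$$
with the uniform probabilities on the other two factors. We call $Q_z$ the box of the triple. Keep those triples of $\omega$ whose boxes meet no other box of $\omega$, and define
$$Y_0=X'+V'+\sum_{\text{kept}}W_{z,B,b}.$$
The kept boxes are disjoint. So every realization satisfies $\|Y_0-X\|_{C^1}\le C_0\eta$ and $\|Y_0\|_{C^2}\le e^{o(T)}$.

Suppose that $|X(z')|\ge s/4$ and that $Q_z$ meets $Q_{z'}$. Then $z$ lies within $Cr$ of the arc $\phi'_{[-1,1]}(z')$, which has length at most $C|X(z')|$, and $|X(z)|\ge c|X(z')|$. Therefore
\begin{equation}\label{sparse}
\II\{(z,B,b):Q_z\cap Q_{z'}\ne\emptyset\}\le C/L.
\end{equation}

\subsubsection*{Step 3: following one orbit}
Fix $x\in E$ and $u\in S_y(1)$. Put
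$$q=\lfloor(T-\ell)/L\rfloor,\qquad x_j=\phi_{jL}(x),\qquad A_j=\psi_L(x_j).$$
Since $d(x,y)=o(r)$, we may use $S_y$ as the section $S_{x_0}$, after composing $A_0$ with an isometry. Let $N=N(T)$ be integers tending to infinity slowly, as specified in Claim \ref{der}.

We define \emph{admissible} sequences of $q$ triples by induction. After $j$ steps, the orbit of $u$, perturbed by the first $j$ triples, has reached a point $u_j\in S_{x_j}(1)$. Let $D_j$ be the derivative at $u$ of this perturbed holonomy, so that $u_0=u$ and $D_0=I$. The next triple $(z_j,B_j,b_j)$ must satisfy three conditions.
\begin{enumerate}
\item $z_j\in\phi'_{[3,4]}(S_{x_j}(1))$. We let $H$ be the $X'$-holonomy from $S_{x_j}$ to $S_{z_j}$, and put $J_j=DH(u_j)$.
\item $B_j=e^{-\eta}R_j$. Here $R_j=I$ if $N\nmid j$. If $N\mid j$, then $R_j$ is the first element of $\SR$, in a fixed order, which maximizes $\|{\wedge^k}(\psi_{NL}(x_j)J_j^{-1}RJ_jD_j)\|$.
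\item $b_j=H(v)-B_jH(u_j)$ for some $v$ with $|v|\le1$ and $|A_jv|\le\frac12$.
\end{enumerate}
By Claim \ref{hol}, $H$ is $2$-bi-Lipschitz on the unit ball. It vanishes at a point of that ball, so $|H|\le4$ there and $|b_j|\le12$. The field $W_{z_j,B_j,b_j}$ moves the orbit of $u_j$ onto the $X'$-orbit of $v$. Thus $u_{j+1}=A_jv+o(1)$ lies in $S_{x_{j+1}}(1)$, and
\begin{equation}\label{block}
D_{j+1}=\bigl(A_jJ_j^{-1}B_jJ_j+o(1)\bigr)D_j .
\end{equation}

From $u_q$ we continue along $X'+V'$. After the bounded time $T-qL$ we are within $O(r)$ of $y$, by Gronwall's inequality and (a). Near $y$ the field $V'$ vanishes, by (c). So the curve crosses the interior of $S_y(K_1)$, where $K_1\ge1$ does not depend on $T$. We stop there and call the whole curve $\zeta$. The errors in the transit times add up to $O(Tr/s)=o(s)$. Hence $\zeta$ has duration $T+o(s)$, and
\begin{equation}\label{track}
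d(\zeta(t),\gamma_x(t))=o(s).
\end{equation}

The box $Q_{z_j}$ is within $O(r)$ of $\gamma_x([jL+3,jL+5])$, and $\Gamma$ is within $o(r)$ of $\gamma_x([0,1]\cup[T-\ell,T])$. By (b), the boxes $Q_{z_j}$ are pairwise disjoint and $z_j\in Z$. By (b), \eqref{track} and the property of short arcs, $\zeta$ meets each $Q_{z_j}$ only during the intended crossing. By (c), $V'$ vanishes near $\zeta$ until it reaches $u_q$. So $\zeta$ is an orbit of $X'+V'+\sum_jW_{z_j,B_j,b_j}$.

For an admissible sequence $\xi$, let $F(\xi)$ be the set of triples whose boxes meet $\zeta\cup\bigcup_jQ_{z_j}$. If $\xi$ is realized in the sense of \eqref{mecke}, then its triples are kept and $\zeta$ is the $Y_0$-orbit of $u$. Let $\Omega_x$ be the random set of those $u\in S_y(1)$ for which some admissible sequence is realized.

\begin{claim}\label{prob}
For every $u\in S_y(1)$,
$$\mathbb P(u\in\Omega_x)\ge\exp\Bigl(-T\Bigl(\chi+\tau_L+\frac{C\log L}L\Bigr)\Bigr).$$
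\end{claim}

\begin{proof}
At step $j$, the allowed points $z_j$ fill a volume of at least $cr^m|X(x_j)|$, and so have intensity at least $c/L$. The required matrix has probability $1/\#\SR$. By the singular value decomposition of $A_j$, the allowed $v$, and hence the allowed $b_j$, fill a volume of at least
$$c\big/\max_{0\le i\le m}\|{\wedge^i}A_j\|\ge c\,e^{-L\chi-\Delta_L(x_j)}.$$
By Fubini's theorem and (e), the admissible sequences have $\II^q$-measure at least $(c/L)^qe^{-T(\chi+\tau_L)}$.

After time $T-\ell$, the curve $\zeta$ is $o(s)$-close to $\Gamma$, so it meets no box $Q_z$ with $z\in Z$. Before that time it consists of $X'$-arcs and crossings of the boxes $Q_{z_j}$. This part and the boxes $Q_{z_j}$ are covered by at most $2T$ boxes to which \eqref{sparse} applies. Thus $\II(F(\xi))\le CT/L$.

A realized sequence is the ordered list of the triples of $\omega$ whose boxes are met by the $Y_0$-orbit of $u$ during $[0,T-1]$. Hence at most one sequence is realized, and the left side of \eqref{mecke} equals $\mathbb P(u\in\Omega_x)$. The claim follows.
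\end{proof}

We now fix $L$ so large that $2\kappa\le\lambda_k$ and
\begin{equation}\label{L}
\tau_L+\frac{C\log L}L+k\kappa<\eps .
\end{equation}
Let $G$ be the map sending a point near $S_y(1)$ in $S_y$ to the crossing of its $Y_0$-orbit with the interior of $S_y(K_1)$ at a time in $(T-1,T+1)$, when there is one. This crossing is unique by the property of short arcs. So $G$ is one smooth map, defined on an open set which contains every $\Omega_x$.

\begin{claim}\label{der}
If $N\to\infty$ slowly enough, then for $u\in\Omega_x$ we have
$$\|{\wedge^k}DG(u)\|\ge e^{T(\chi-k\kappa)-o(T)}.$$
Moreover, $\|{\wedge^i}\psi_t^{Y_0}\|\le e^{t(\chi_i-i\kappa)+o(T)}$ for all $i$, along every subarc of $\zeta$ of duration $t$.
\end{claim}

\begin{proof}
The error in \eqref{block} is uniform over all choices of triples, and does not depend on $N$. Let $N$ grow so slowly that $N=o(T)$, that the inequality in (e) holds for $NL$, and that this error times $e^{O(N)}$ still tends to zero. Let $N\mid j$ and $j+N\le q$. The matrices $B_{j+1},\dots,B_{j+N-1}$ are scalar, so
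$$D_{j+N}D_j^{-1}=(I+o(1))\,e^{-\kappa NL}\,\psi_{NL}(x_j)J_j^{-1}R_jJ_j .$$
Together with Lemma \ref{rot} and the choice of $R_j$, this gives
\begin{align*}
\log\|{\wedge^i}(D_{j+N}D_j^{-1})\|&\le NL(\chi_i-i\kappa)+\Delta_{NL}(x_j)+C,\\
\log\|{\wedge^k}D_{j+N}\|-\log\|{\wedge^k}D_j\|&\ge NL(\chi-k\kappa)-\Delta_{NL}(x_j)-C.
\end{align*}
The sum of $\Delta_{NL}(x_j)+C$ over all these $j$ is at most $\tau_{NL}T+CT/N=o(T)$. Any subarc of $\zeta$ consists of such groups of $N$ steps and of at most two arcs of duration $O(N)$. These two arcs change the norms by a factor $e^{o(T)}$ at most. The sections are almost orthogonal to $Y_0$, so the derivatives of holonomies and $\psi^{Y_0}$ agree up to bounded factors at both ends. Summing the inequalities proves the claim.
\end{proof}

\subsubsection*{Step 4: counting periodic orbits}
By (d) and \eqref{track}, the sets $\Omega_x$, $x\in E$, are pairwise disjoint. By Claim \ref{prob} and Fubini's theorem, we can fix a realization for which their union $\Omega$ satisfies
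$$\Leb(\Omega)\ge c\exp\Bigl(T\Bigl(h-\eps-\chi-\tau_L-\frac{C\log L}L\Bigr)\Bigr).$$
By Lemma \ref{rot} and Claim \ref{der}, there are $R\in\SR$ and $\Omega'\subset\Omega$, with $\Leb(\Omega')\ge\Leb(\Omega)/\#\SR$, such that
\begin{equation}\label{trace}
|\tr{\wedge^k}(R\,DG(u))|\ge e^{T(\chi-k\kappa)-o(T)}\qquad(u\in\Omega').
\end{equation}
Consider $\Psi(u)=u-RG(u)$. We have $\det D\Psi=\sum_i(-1)^i\tr\wedge^i(R\,DG)$. By \eqref{gap}, \eqref{trace} and Claim \ref{der}, the term $i=k$ dominates on $\Omega'$. Thus $|\det D\Psi|\ge e^{T(\chi-k\kappa)-o(T)}$ there. Also $|\Psi|\le K_2:=1+2K_1$ on $\Omega'$. The area formula gives
$$\int_{|b|\le K_2}\#\bigl(\Omega'\cap\Psi^{-1}(b)\bigr)\,db=\int_{\Omega'}|\det D\Psi(u)|\,du .$$
In the resulting lower bound the factors $e^{-T\chi}$ and $e^{T\chi}$ cancel. By \eqref{L}, for large $T$ some $b$ has at least $e^{(h-2\eps)T}$ preimages in $\Omega'$. Choose a finite set of that many preimages, and let $P$ be its image under $G$. If $p=G(u)\in P$, then $u=Rp+b$. So $\#P\ge e^{(h-2\eps)T}$.

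Apply Claim \ref{kick} with $K_0=K_2$, and put
$$Y=Y_0+W_{y,R,b},\qquad S=S_y(2K_1).$$
Then $\|Y-X\|_{C^1}\le C_0\eta$, so $Y\in\SU$, and $\|Y\|_{C^2}\le e^{o(T)}$. By (c) and the definition of $Z$, we have $Y_0=X'$ on the new box $Q_y(K_2/\eta)$. Hence
$$\phi_1^Y(p)=\phi'_1(Rp+b)=\phi_1^{Y_0}(u).$$
By (b), \eqref{track} and the property of short arcs, after time $1$ the curve $\zeta$ does not meet this box again before it ends at $G(u)=p$. So $p$ is periodic for $Y$, with period $T+o(1)$, and its orbit is $o(s)$-close to $\gamma_x$.

Since $|Y-(X+V)|=O(r)$, items (i) and (iv) follow from (b) and (e). Item (ii) follows from Claim \ref{der}, after splitting an arc at $p$ if necessary. The derivative of the return map at $p$ is $DG(u)R$, so (iii) is \eqref{trace}. \qed

\subsection{Proof of Proposition \ref{P3}}
Let $n=\lfloor T\rfloor$, and cut the orbit of each $p\in P$ into $n$ arcs of equal duration. At $p$ use the section $S$, with its exponential coordinate translated so that $p$ is the origin. At the other cut points use normal discs. These coordinates are not magnified. Let $F_{p,j}$, $j\in\Z/n\Z$, be the successive holonomies. Then $F_{p,j}(0)=0$, and the matrices $DF_{p,j}(0)^{\pm1}$ are uniformly bounded.

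\begin{claim}\label{dich}
The periodic sequence $A_j=DF_{p,j}(0)$ is $(e^{o(T)},\kappa/2)$-hyperbolic.
\end{claim}

\begin{proof}
Put $\chi'=\chi-k\kappa$. By (ii) and \eqref{gap}, for $0\le b-a\le n$,
$$\|{\wedge^k}A_{a,b}\|\le e^{(b-a)\chi'+o(T)},\qquad\|{\wedge^{k\pm1}}A_{a,b}\|\le e^{(b-a)(\chi'-\kappa)+o(T)}.$$
By (iii), the product of the $k$ largest moduli of eigenvalues of $A_{0,n}$ is at least $e^{n\chi'-o(T)}$. Comparing with $\wedge^{k\pm1}$, we see that these $k$ moduli are greater than one and that the others are smaller than one. Let $E^u_j\oplus E^s_j$ be the corresponding splitting, and let $\mathcal J_{a,b}$ be the Jacobian of $A_{a,b}$ on $E^u_a$.

Since $\mathcal J_{a,b}\mathcal J_{b,a+n}\ge e^{n\chi'-o(T)}$, the upper bound for the second factor gives $\mathcal J_{a,b}\ge e^{(b-a)\chi'-o(T)}$. Write $A_j=\left(\begin{smallmatrix}U_j&C_j\\0&N_j\end{smallmatrix}\right)$ with respect to $E^u\oplus(E^u)^\perp$. Then
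$$\|U_{a,b}^{-1}\|\le\frac{\|{\wedge^{k-1}}A_{a,b}\|}{\mathcal J_{a,b}},\qquad
\|N_{a,b}\|\le\frac{\|{\wedge^{k+1}}A_{a,b}\|}{\mathcal J_{a,b}},$$
and both are at most $e^{-\kappa(b-a)+o(T)}$. By periodicity, both are at most $e^{-\kappa(b-a)/2+o(T)}$ for all $a\le b$. The space $E^s_a$ is the graph of the map $-\sum_{j\ge a}U_{a,j+1}^{-1}C_jN_{a,j}$, whose norm is at most $e^{o(T)}$. So the projections of the splitting have norm at most $e^{o(T)}$, and the claim follows.
\end{proof}

By (i), the $C^2$ bound on $Y$ and the implicit function theorem, we can choose $\Theta=e^{o(T)}\ge T$ with the following properties. The maps $F_{p,j}$ and their transit times are defined on $B(1/\Theta)$ and have $C^2$ norm at most $\Theta$. The sequences of Claim \ref{dich} are $(\Theta,\kappa/2)$-hyperbolic. The radius of $S$ and the lower bounds in (i) exceed $2/\Theta$.

Let $\pi_p$ be the unstable projection at $p$, so that $\|\pi_p\|\le\Theta$. By the pigeonhole principle, there is $P'\subset P$ with $\#P'\ge e^{-o(T)}\#P$ on which $p$ and $\pi_p$ vary by less than $\Theta^{-20}$.

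Fix $\mathbf p=(p_l)\in(P')^\Z$. For $j=ln+i$ with $0\le i<n-1$, put $F_j=F_{p_l,i}$ and $A_j=DF_j(0)$. For $i=n-1$, write $p=p_l$ and $p'=p_{l+1}$, and put
$$F_j=F_{p,n-1}+p-p',\qquad A_j=\bigl(\pi_{p'}\pi_p+(I-\pi_{p'})(I-\pi_p)\bigr)DF_{p,n-1}(0).$$
Solutions of $u_{j+1}=F_j(u_j)$ describe orbits of $Y$. The matrix in brackets equals $I+(\pi_{p'}-\pi_p)(2\pi_p-I)=I+O(\Theta^{-19})$, and it carries the splitting at $p$ to the splitting at $p'$. Each complete period contributes a factor $2\Theta e^{-\kappa n/2}\le e^{-\kappa n/4}$ to the estimates of \S\ref{hypseq}. Hence $(A_j)$ is $(2\Theta^2,\kappa/4)$-hyperbolic, and $\|\SL^{-1}\|\le\Theta^3$ for large $T$.

We have $|F_j(0)|\le\Theta^{-20}$ and $\|DF_j(u)-A_j\|\le\Theta|u|+O(\Theta^{-19})$. So the map
$$(u_j)\longmapsto\SL^{-1}\bigl(F_j(u_j)-A_ju_j\bigr)_j$$
is a contraction of the ball of radius $\Theta^{-5}$ in $\ell^\infty$. Therefore $u_{j+1}=F_j(u_j)$ has exactly one solution in this ball, and it satisfies $|u_j|\le2\Theta^{-17}$. Define $\Xi(\mathbf p)=p_0+u_0\in S$. By uniqueness and compactness, $\Xi$ is continuous.

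Adding up the errors in the transit times, we see that the orbit of $\Xi(\mathbf p)$ is $O(\Theta^{-15})$-close to that of $p_0$ during one period. By (i) and the property of short arcs, it first returns to $S$ at the end of this period. Thus $\Xi$ intertwines the shift with the first return map, and the return time is $T+o(1)$.

The map $\Xi$ is injective. Indeed, suppose that $\Xi(\mathbf p)=\Xi(\mathbf p')$. Then the orbits of $p_0$ and $p'_0$ are $O(\Theta^{-15})$-close during one period. The crossings of the second orbit with the sections of the first form a periodic solution, of norm less than $\Theta^{-5}$, for the constant sequence $p_0$. By uniqueness this solution is zero, so $p_0'=p_0$. Applying the shift gives $\mathbf p=\mathbf p'$.

Let $\Lambda$ be the union of the orbits through the image of $\Xi$. The flow on $\Lambda$ is a suspension of the full shift on $P'$ with roof $T+o(1)$. Its entropy is therefore at least $h-2\eps-o(1)$. Along each solution we have $\|DF_j(u_j)-A_j\|=O(\Theta^{-16})$. So the operator associated with $(DF_j(u_j))$ has an inverse of norm at most $2\Theta^3$. By \S\ref{hypseq}, the linear Poincar\'e flow is uniformly hyperbolic on $\Lambda$, and hence $\Lambda$ is hyperbolic. Finally, an orbit which stays close enough to $\Lambda$ defines a sequence $\mathbf p$ and a solution of norm less than $\Theta^{-5}$, so it lies in $\Lambda$. Thus $\Lambda$ is locally maximal, and it is the required horseshoe. \qed

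\section{Entropy Flexibility of Generic Vector Fields}\label{s4}

\subsection{Suspension flows}
We pass from horseshoes to exact values of the entropy through \cite[Theorem~1]{AOR}. We include a short proof of the case we need.

\begin{lemma}[Arbieto--Oprocha--Rego]\label{susp}
Let $\phi$ be the suspension of a transitive shift of finite type under a continuous roof $\varrho>0$. Every $c\in[0,h_{top}(\phi))$ is the entropy of the suspension of a strictly ergodic subshift.
\end{lemma}

\begin{proof}
Present the shift by a graph. By Abramov's formula, it has an ergodic measure $\nu$ with $h_\nu>c\int\varrho\,d\nu$. Let $\eps>0$. The Shannon--McMillan--Breiman and Birkhoff theorems give $N$ and a set $\mathcal W$ of at least $e^{N(h_\nu-\eps)}$ loops of length $N$ at one vertex, along which the mean of $\varrho$ is always at most $\int\varrho\,d\nu+\eps$. By Grillenberger's theorem \cite{Gr}, there is a strictly ergodic $Z\subset\mathcal W^\Z$ with entropy greater than $\log\#\mathcal W-\eps$. Choose an irrational $\vartheta$ such that no $e^{2\pi ij\vartheta}$ with $j\neq0$ is a measurable eigenvalue of $Z$. Then the product of $Z$ with the rotation by $\vartheta$ is uniquely ergodic.

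Fix $w\in\mathcal W$ and $a\in[0,1]$. Given $(z,t)\in Z\times\R/\Z$, keep the loop $z_j$ if $t+j\vartheta\in[0,a)$, replace it by $w$ otherwise, and concatenate. Preimages of cylinders under this coding have null boundary, so the frequencies of words converge uniformly. Hence the coded sequences generate a uniquely ergodic subshift. Call its measure $\nu_a$; the support of $\nu_a$ is strictly ergodic.

The codes for $a$ and $a'$ differ on a set of density at most $|a-a'|$. So $h_{\nu_a}/\int\varrho\,d\nu_a$ is continuous in $a$. It vanishes at $a=0$, and it exceeds $c$ at $a=1$ if $\eps$ is small. Thus it equals $c$ for some $a$.
\end{proof}

\subsection{Proof of Theorem \ref{B} for Vector Fields}
Fix countable bases of the space of compact subsets of $M$ and of the space of probability measures on $M$, each containing the whole space. Let $O,O'$ be members of these bases, and let $c\ge0$ be rational. Let $\SA(O,O',c)$ be the set of vector fields having a horseshoe $\Lambda\in O$ with $h_{top}(\Lambda)>c$, all of whose invariant measures lie in $O'$. This set is open, by persistence of horseshoes. So the vector fields which lie on the boundary of none of these countably many sets form a residual set. Let $X$ be one of them. Then
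\begin{equation}\label{baire}
X\in\overline{\SA(O,O',c)}\quad\Longrightarrow\quad X\in\SA(O,O',c).
\end{equation}

Let $\mu$ be an ergodic measure of $X$ with $\supp\mu\in O$, $\mu\in O'$ and $h_\mu>c$. Theorem \ref{A} and \eqref{baire} give $X\in\SA(O,O',c)$. This proves (1).

By (1) and the variational principle, for each $c\in[0,h_{top}(X))$ the field $X$ has a horseshoe of entropy greater than $c$. Lemma \ref{susp} gives a strictly ergodic subset of it with topological entropy $c$. Its unique invariant measure is ergodic and has entropy $c$. This proves (2).

These horseshoes persist, so $h_{top}$ is lower semicontinuous at $X$. Conversely, suppose that $X_j\to X$ and $h_{top}(X_j)>c$, with $c\geq0$ rational. Take $O,O'$ to be the whole spaces. By Theorem \ref{A} and the variational principle, each $X_j$ lies in $\overline{\SA(O,O',c)}$. Hence so does $X$, and \eqref{baire} gives $h_{top}(X)>c$. This proves (3). \qed

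\section{Applications to Diffeomorphisms}\label{s5}

The suspension of a $C^1$ diffeomorphism is a $C^1$ flow, but its generator is a priori only continuous. An observation of Hart \cite{Ha} removes this obstacle.

\begin{lemma}[Hart]\label{hart}
A $C^1$ flow $\hat\phi$ on a closed manifold is $C^1$ conjugate to the flow of a $C^1$ vector field.
\end{lemma}

\begin{proof}
Embed the manifold smoothly in a Euclidean space, and let $\pi$ be a smooth retraction of a tubular neighborhood. Put $\bar x=\frac1a\int_0^a\hat\phi_t(x)\,dt$ and $H(x)=\pi(\bar x)$. For small $a>0$, the map $H$ is $C^1$-close to the identity, so it is a diffeomorphism. Moreover,
$$\frac d{dt}\Big|_{t=0}H(\hat\phi_tx)=D\pi(\bar x)\,\frac{\hat\phi_a(x)-x}a$$
is a $C^1$ function of $x$. So $H\hat\phi_tH^{-1}$ has a $C^1$ generator.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B} for diffeomorphisms]
Let $f\in\Diff^1(M)$, and let $\mu$ be ergodic with positive entropy. Suspend $f$ with roof $1$, and give the resulting $C^1$ manifold a compatible smooth structure. Lemma \ref{hart} gives a $C^1$ vector field $X$ which has a $C^1$ embedded copy of $M$ as a global section, with return map $f$ and return time $1$. The suspension $\hat\mu$ of $\mu$ is ergodic and has entropy $h_\mu(f)$.

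Take $X_n\to X$ with horseshoes $\Lambda_n$ approximating $\hat\mu$. By the implicit function theorem, the return maps $f_n$ of $X_n$ to $M$ tend to $f$ in $\Diff^1(M)$, and the return times tend uniformly to $1$. The set $\Lambda_n\cap M$ is a transitive, totally disconnected, locally maximal hyperbolic set of $f_n$ with positive entropy. Hence it is a horseshoe.

Abramov's formula gives $\liminf h_{top}(\Lambda_n\cap M)\ge h_\mu(f)$. Transversality gives $\Lambda_n\cap M\to\supp\mu$. Any limit of invariant measures on $\Lambda_n\cap M$ has suspension $\hat\mu$, and so equals $\mu$. This proves Theorem \ref{A}.

The argument of Section \ref{s4} uses only Theorem \ref{A}, persistence of horseshoes and Lemma \ref{susp}. With $\varrho\equiv1$ it proves Theorem \ref{B} in $\Diff^1(M)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Let $f$ be as in Theorem \ref{B}. Item (2) gives the intermediate entropy property. Choose $C^\infty$ diffeomorphisms $g_n\to f$ in the $C^1$ topology. For large $n$ they are homotopic to $f$. By Yomdin's theorem \cite{Yo}, $h_{top}(g_n)$ is at least the logarithm of the spectral radius of $(g_n)_*=f_*$. By item (3), $h_{top}(g_n)\to h_{top}(f)$.
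\end{proof}

\end{document}
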